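# Boolean Edge CSPs with Arbitrary Δ-Matroids in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that solves Boolean edge CSPs with *arbitrary* Δ-matroid constraints, given by lists of tuples, in time $|I|^{O(\log |I|)}$. Consequently, unless NP has quasi-polynomial algorithms, Feder's hardness theorem accounts for every NP-hard Boolean edge CSP with constants.

The algorithm runs in polynomial time when each constraint is even, comes from an efficiently coverable class, or has arity at most five. This strictly extends both tractability theorems of Kazda, Kolmogorov and Rolínek, and it gives a P versus NP-complete dichotomy for languages with constants of arity at most five. Polynomial time for all Δ-matroids remains open.

## 1 Introduction

An edge CSP is a constraint satisfaction problem in which each variable occurs in exactly two constraints. The basic example is perfect matching. Feder [7] proved that, over the Boolean domain and in the presence of constants, this restriction can make a hard problem easier only if all relations are Δ-matroids. It is conjectured that all Δ-matroids are tractable; see Shao and Živný [17], who record the conjecture as open.

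Polynomial algorithms were found for symmetric [4], compact [10], co-independent [7], local and binary [6, 9], linear [9] and zebra [8] Δ-matroids. Kazda, Kolmogorov and Rolínek [12] extended the blossom algorithm to all *even* Δ-matroids. From this they derived tractability of *efficiently coverable* classes, which subsume the earlier ones when relations are given by lists. To our knowledge this is the strongest result so far. It does not cover all Δ-matroids of arity four.

The main result of this paper removes every assumption on the Δ-matroids, at the price of a logarithm in the exponent. The logarithm depends only on the constraints that are outside a fixed efficiently coverable class and have arity at least six. We do not prove the conjecture in full, and we do not treat weights.

The algorithm rests on two facts. First, exact solving reduces to solving up to one inconsistent variable. Second, when two inconsistent variables remain, the variables split into classes that can be examined one at a time, and at most one class is large. The second fact takes most of the work, because a single constraint may meet many classes.

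Several ingredients have precedents. Changing the parity of one constraint at a time is the method of Cornuéjols and Sebő for general factors [4, 16]; see also [13]. Guessing one tuple of one constraint appears in [8, 12]. Lemma 15 is modeled on the role of factor-critical graphs in packing edges and triangles [5]. Keeping a list of near-solutions follows the matching algorithm based on the Gallai–Edmonds theorem in [14, Chapter 9], and our signatures resemble the compact representations of [3]. The covers in Section 7 relax those of [8, 12].

Section 2 states the results, Section 3 derives the classification, and Section 4 gives an example beyond the earlier methods. The algorithm is described in Section 5 and proved correct in Section 6. Section 7 treats the polynomial case.

## 2 Preliminaries

**Definition 1.** An *edge CSP instance* $I$ has a set $V$ of variables and a set of constraints. A constraint $C$ has a scope $\sigma_C\subseteq V$ and a relation in $\{0,1\}^{\sigma_C}$, also denoted by $C$ and given as a list of tuples. Each variable lies in the scopes of exactly two constraints.

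A *port* is a pair $(v,C)$ with $v\in\sigma_C$. A *labeling* $f$ assigns 0 or 1 to every port so that the tuple $f(C)$ lies in $C$ for every $C$. A *defect* of $f$ is a variable whose two ports have different values, and $\operatorname{def}(f)$ is the number of defects. A *solution* is a labeling without defects. A labeling is *optimal* if it minimizes $\operatorname{def}$.

These are the valid edge labelings and inconsistent variables of [12]. We write $\mathrm{CSP}_{\rm edge}(\Gamma)$ for the problem of deciding solvability when all relations come from $\Gamma$.

The tuple $\alpha\oplus v$ is $\alpha$ with coordinate $v$ flipped, and $\alpha\,\Delta\,\beta$ is the set of coordinates where $\alpha$ and $\beta$ differ. The *parity* of a tuple is the parity of its number of ones.

**Definition 2.** A nonempty relation $M$ is a *Δ-matroid* if for all $\alpha,\beta\in M$ and $v\in\alpha\,\Delta\,\beta$, either $\alpha\oplus v\in M$, or $\alpha\oplus v\oplus w\in M$ for some $w\ne v$ in $\alpha\,\Delta\,\beta$. We call this *exchange from $\alpha$ towards $\beta$ at $v$*. The Δ-matroid is *even* if all its tuples have the same parity.

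**Proposition 3 ([2]).** *Take a conjunction of Δ-matroids in which every variable occurs at most twice, and existentially quantify the variables that occur twice. The resulting relation is empty or a Δ-matroid.*

In particular, fixing or projecting out coordinates preserves Δ-matroids, as long as the result is nonempty.

**Definition 4 ([12]).** Tuples $\alpha$ and $\alpha\oplus u\oplus v$ of $M$, with $u\neq v$, are *even-neighbors* if $\alpha\oplus u\notin M$. The Δ-matroid $M$ is *coverable* if for each $\alpha\in M$ there is an even Δ-matroid $M_\alpha$ with the following property. Every $\gamma$ reachable from $\alpha$ through even-neighbors lies in $M_\alpha$, and $\gamma\oplus u\oplus v\in M_\alpha\setminus M$ implies $\gamma\oplus u,\gamma\oplus v\in M$. A class is *efficiently coverable* if the sets $M_\alpha$ can be listed in polynomial time.

**Theorem 5 (Feder [7]).** *Let $\Gamma$ be a language of nonempty relations containing $\{0\}$ and $\{1\}$. If $\mathrm{CSP}(\Gamma)$ is NP-hard and some relation of $\Gamma$ is not a Δ-matroid, then $\mathrm{CSP}_{\rm edge}(\Gamma)$ is NP-hard.*

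**Theorem 6 (Kazda, Kolmogorov, Rolínek [12]).** *For constraints from an efficiently coverable class, in particular for even Δ-matroids, an optimal labeling can be found in polynomial time.*

Fix an efficiently coverable class $\mathcal K$. We may assume that it contains all even Δ-matroids and the unary relation $\{0,1\}$, and that the input marks the constraints taken from $\mathcal K$. A constraint is *easy* if it is so marked or has arity at most five, and *hard* otherwise. The *weight* $\mu(I)$ is the number of ports at hard constraints.

**Theorem 7.** *An optimal labeling of an edge CSP instance $I$ with arbitrary Δ-matroid constraints can be found in deterministic time $|I|^{O(\log(\mu(I)+2))}$, and hence in time $|I|^{O(\log|I|)}$.*

The base case is of independent interest.

**Theorem 8.** *If every constraint comes from $\mathcal K$ or is a Δ-matroid of arity at most five, then an optimal labeling can be found in polynomial time.*

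The representation by lists matters: with a membership oracle, already matroid parity needs exponentially many queries [11].

## 3 Implications

**Corollary 9.** *Let $\Gamma$ be a finite language of nonempty Boolean relations containing $\{0\}$ and $\{1\}$.*

1. *If $\Gamma$ is one of Schaefer's tractable languages, then $\mathrm{CSP}_{\rm edge}(\Gamma)$ is in P.*
2. *If $\Gamma$ consists of Δ-matroids, then $\mathrm{CSP}_{\rm edge}(\Gamma)$ is solvable in quasi-polynomial time. It is in P if each relation is coverable or has arity at most five.*
3. *In all other cases $\mathrm{CSP}_{\rm edge}(\Gamma)$ is NP-complete.*

*Proof.* Parts 1 and 3 follow from Schaefer's dichotomy [15] and Theorem 5. Part 2 follows from Theorems 7 and 8, because a finite set of coverable Δ-matroids is efficiently coverable. ∎

Thus no language of Δ-matroids is NP-hard unless NP has quasi-polynomial algorithms. For languages with constants of arity at most five, the classification into P and NP-complete is now complete.

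## 4 A Δ-matroid that is not coverable

**Example 10.** Let
$$N=\big(\{000,110,101,011\}\times\{0,1\}\big)\cup\{1111\}.$$
To check exchange, suppose that $\alpha\in N$ and $\kappa=\alpha\oplus v\notin N$. If $\kappa=1110$, all four neighbors of $\kappa$ are in $N$. Otherwise $\kappa$ has a single 1 among its first three coordinates. Every tuple of $N$ then differs from $\kappa$ in one of these three, and flipping any of them leads into $N$. So $N$ is a Δ-matroid.

The sequence $0000,1100,1111$ is a chain of even-neighbors, so a cover $N_{0000}$ would contain $0000$ and $1111$. By exchange at the last coordinate and by symmetry, we may assume that it contains $1001\notin N$. Definition 4 then requires $1000\in N$, which is false.

Hence Theorem 8 goes beyond Theorem 6. The example also shows the difficulty for blossom arguments. From $1100$, flipping the third coordinate forces a flip of the fourth. From $0000$, the fourth coordinate can be flipped alone and is tied to no other. What a search can do at a constraint therefore depends on the tuple it has reached there. Our algorithm keeps a separate witness for each such tuple.

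## 5 Algorithm

### 5.1 Setup

From now on all relations are Δ-matroids. For $U\subseteq V$, we write $f_U$ for the restriction of $f$ to the ports of $U$, and $\gamma_U$ for the restriction of a tuple $\gamma$ to its coordinates in $U$. The *$U$-section of $C$ at $\gamma$* is the set of all $\eta$ such that replacing $\gamma_U$ by $\eta$ in $\gamma$ gives a tuple of $C$.

**Derived instances.** We use three constructions.

- The *projection* $I\langle U\rangle$ has variables $U$, and each relation is projected to its coordinates in $U$. Labelings of $I$ restrict to labelings of $I\langle U\rangle$, and labelings of $I\langle U\rangle$ lift to labelings of $I$.
- The instance $I[U;f]$ has variables $U$, and each $C$ is replaced by its $U$-section at $f(C)$.
- The instance $I[C=\beta]$ has the relation of $C$ replaced by $\{\beta\}$.

None of these enlarges a list. We regard singletons as easy, and also relations obtained from easy constraints by fixing and projecting; for the latter we remember how they were obtained. Let $\mu(U)$ count the ports of $U$ at hard constraints. A derived instance with variables in $U$ has weight at most $\mu(U)$.

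**Moves.** Let $v\in\sigma_C$ be a defect of $f$. If $f(C)\oplus v\in C$, flipping the port $(v,C)$ is a *half-move*. If $f(C)\oplus v\oplus w\in C$ with $w\ne v$, flipping $(v,C)$ and $(w,C)$ is a *full move from $v$ to $w$ at $C$*. Half-moves and full moves to a defect lower $\operatorname{def}$ and are called *augmenting*. Any other move carries the defect from $v$ to $w$.

If a labeling $g$ differs from $f$ at $(v,C)$, exchange gives a move that flips only ports where $f$ and $g$ differ. We call it a move *towards $g$*. Such a port exists whenever $v$ is not a defect of $g$. A *walk from $v$ towards $g$* repeats this with the moving defect, until a move is augmenting or the defect arrives at a defect of $g$. It is short, because every move reduces the number of ports that differ from $g$. The same reason gives the following.

**Observation 11.** *If $\operatorname{def}(g)<\operatorname{def}(f)$, then moves towards $g$ lead from $f$ to an augmenting move in polynomial time.*

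**Definition 12.** An *$r$-family* for an instance with $V\neq\emptyset$ provides, for each $v\in V$, a labeling with exactly $r$ defects, one of which is $v$. The task $\mathrm{Improve}_r$ is: given $I$ and an $r$-family, find a labeling with fewer than $r$ defects, or correctly report that $I$ has no solution.

The next three lemmas are proved in Section 6.1.

**Lemma 13.** *Let $r\geq1$. With $O(|V|^2)$ calls to $\mathrm{Improve}_r$ on projections of $I$, and polynomial further time, we can find a labeling of $I$ with fewer than $r$ defects or conclude that $I$ has no solution.*

Our main tool compares two labelings. Suppose $V$ is partitioned into $A$ and $Y$. A move that starts in $A$ is *successful* if it lowers the number of defects in $A$, and *neutral* otherwise. So the neutral moves are the full moves to variables of $A$ that are not defects.

**Lemma 14 (Comparison).** *Fix $r\ge1$, and call a labeling admissible if it has exactly $r$ defects in $A$. Suppose that for each $a\in A$ we are given an admissible labeling with a defect at $a$. Given admissible $f$ and $g$, we can compute in polynomial time two sequences of neutral moves, one from $f$ and one from $g$, such that (a) or (b) holds.*

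*(a) One of the sequences ends in a labeling that admits a successful move.*

*(b) The sequences end in labelings that agree on all ports of $A$. Moreover, for every $C$, the tuples $f(C)_A$ and $g(C)_A$ have the same parity, and $C$ has the same $Y$-section at $f(C)$ and at $g(C)$.*

**Lemma 15.** *Suppose we have a 1-family for $I$, and let $f$ be one of its members. Let $\pi(g)$ be the number of constraints $C$ for which $g(C)$ and $f(C)$ differ in parity. From any labeling $g$ with $\operatorname{def}(g)\le\pi(g)$ we can compute a solution in polynomial time.*

### 5.2 Removing the last defect

The procedure $\mathrm{Solve}(I)$ finds a solution or reports that none exists. Put $\mu=\mu(I)$. The case $\mu=0$ is handled in Section 7, so let $\mu>0$. By Lemma 13 it suffices to implement $\mathrm{Improve}_1$ on projections of $I$.

Let $J$ be such a projection, and let $f$ be a member of its 1-family. For every constraint $C$ and every $\beta\in C$ whose parity differs from that of $f(C)$, apply Lemma 13 with $r=2$ to $J[C=\beta]$. If some call returns a labeling $g$, then $\operatorname{def}(g)\le1\le\pi(g)$, and Lemma 15 gives a solution of $J$.

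Otherwise $J$ has no solution. Indeed, a solution has an even number of ports with value 1, while $f$ has an odd number. So a solution would differ from $f$ in parity at some constraint, and it would solve one of the instances $J[C=\beta]$.

It remains to implement $\mathrm{Improve}_2$ on instances of weight at most $\mu$.

### 5.3 Removing one of two defects

Let $\partial f$ be the set of ports that have value 1 and belong to defects of $f$. It records the defects together with their orientations. The *signature of $f$ at $C$* is $(C,f(C),\partial f)$.

We maintain a list $\mathcal L$ of labelings with exactly two defects. A labeling is *known* if, for each $C$, some member of $\mathcal L$ has the same signature at $C$. Two variables are *paired* if they are the two defects of a member of $\mathcal L$. To *record* a labeling means the following: if it has fewer than two defects, output it and stop; otherwise add it to $\mathcal L$ unless it is known.

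**Algorithm 1 ($\mathrm{Improve}_2$).** Record the members of the 2-family. Then perform the steps below, returning to step 1 whenever $\mathcal L$ grows.

1. For each $f\in\mathcal L$, record the result of every move from $f$.

2. For all $f,g\in\mathcal L$ and each defect $v$ of $f$ that is not a defect of $g$, take a walk from $v$ towards $g$. Record every labeling on it.

3. Partition $V$ into *classes* so that two variables are paired exactly when they lie in different classes. If some class $P$ has $\mu(P)>\mu/2$, call $\mathrm{Solve}(I\langle V\setminus P\rangle)$.
   - If there is no solution, answer "No".
   - Otherwise lift the solution to a labeling $g$, and take $f\in\mathcal L$ with a defect in $P$. Walk from the other defect of $f$ towards $g$ until a move is augmenting or enters $P$. Record the result.

4. For each class $P$ and all $f,g\in\mathcal L$ that have a defect in $P$, apply Lemma 14 with $Y=P$ and $r=1$. Record all labelings in the two sequences. In case (a), also record the result of a successful move.

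5. For each class $P$ and each $f\in\mathcal L$ with a defect in $P$:

   (a) Call $\mathrm{Solve}(I[P;f])$. If it finds a solution, substitute it for $f_P$ and record the result.

   (b) For each constraint $C$ and each port $p$ of a variable $v\in P$, use Solve to look for a labeling $f'$ with the following properties: it agrees with $f$ outside $P$ and at $C$, its only defect in $P$ is $v$, and $p\in\partial f'$. Record $f'$ if it exists.

6. Answer "No".

In step 4, the labelings that Lemma 14 requires are in $\mathcal L$, since every variable outside $P$ is paired with the variables of $P$. The instance in step 5(b) is obtained from $I[P;f]$ by replacing $C$ with a singleton, fixing the two ports of $v$, and deleting $v$. If a relation becomes empty, there is no $f'$.

**Theorem 16.** *Algorithm 1 has the following properties.*

1. *The partition in step 3 exists and has at least two classes.*
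2. *The algorithm takes polynomial time, apart from polynomially many calls to Solve on derived instances of weight at most $\mu/2$.*
3. *If it answers "No", then $I$ has no solution.*

### 5.4 Time complexity

By Lemma 13 and Theorem 16, Solve makes $|I|^{O(1)}$ recursive calls. Each is on an instance with no longer lists and at most half the weight. After $O(\log(\mu+2))$ levels the weight is zero, and the polynomial algorithm of Section 7 applies. So Solve takes time $|I|^{O(\log(\mu+2))}$.

To find an optimal labeling, start from any labeling $f$. Suppose $f$ is not optimal. Among the labelings with fewer defects, let $g$ be one that differs from $f$ at the fewest ports. Every defect of $g$ is a defect of $f$, since otherwise $g$ could move towards $f$. Hence for some defect $v$ of $f$, the projection that omits all other defects of $f$ has a solution. Conversely, any such solution lifts to a labeling with fewer defects than $f$.

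Thus $O(|V|^2)$ calls to Solve yield an optimal labeling. Theorems 7 and 8 follow once the statements above and the case $\mu=0$ are proved.

## 6 Proofs

### 6.1 Moves and comparisons

*Proof of Lemma 13.* First suppose that we have a labeling $f$ with exactly $r$ defects. We maintain a set $A$, initially the set of defects of $f$. For each $a\in A$ we keep a labeling with exactly $r$ defects, all in $A$ and one of them $a$. These labelings restrict to an $r$-family for $I\langle A\rangle$, on which we call $\mathrm{Improve}_r$.

If $I\langle A\rangle$ has no solution, neither has $I$. Otherwise we lift the answer to a labeling $g$ with fewer than $r$ defects in $A$. Starting from $f$, make moves towards $g$ as long as the current labeling has $r$ defects, all in $A$. This is possible because one of these defects is not a defect of $g$. We end either with fewer than $r$ defects, or with $r$ defects of which exactly one is outside $A$. In the second case we add that variable to $A$ and repeat. There are at most $|V|$ rounds.

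If the current labeling has $d>r$ defects, apply this procedure to the projection that omits $d-r$ of them. Its output lifts to a labeling with at most $d-1$ defects. We repeat this at most $|V|$ times. ∎

*Proof of Lemma 14.* We test each labeling we meet for a successful move, and stop with (a) if there is one. So we may assume that all moves starting in $A$ from these labelings are neutral. Below, $f$ and $g$ denote the current labelings, and $\Delta(f,g)$ is the set of ports of $A$ where they differ. We show how to decrease $|\Delta(f,g)|$ as long as it is positive.

If a defect of $f$ has a port in $\Delta(f,g)$, a move towards $g$ at this port decreases $|\Delta(f,g)|$ by two. The same holds with $f$ and $g$ interchanged. So assume that $f$ and $g$ have the same defects in $A$, with the same orientations.

Choose $a\in A$ with a port in $\Delta(f,g)$. It is not a defect, so both its ports are in $\Delta(f,g)$. Let $h$ be the given labeling with a defect at $a$. Some defect $v\in A$ of $f$ is not a defect of $h$. Let $f'$ arise from $f$ by a move towards $h$, say from $v$ to $w$ at $C$.

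*Case 1: $(w,C)\in\Delta(f,g)$.* Replace $f$ by $f'$. This keeps $|\Delta(f,g)|$ unchanged and puts a port of the defect $v$ of $g$ into $\Delta(f,g)$. The next move decreases the distance.

*Case 2: $(w,C)\notin\Delta(f,g)$.* Exchange from $g(C)$ towards $f'(C)$ at $v$ gives a neutral move of $g$ from $v$ to some $w'$. Here either $(w',C)\in\Delta(f,g)$ or $w'=w$. If $(w',C)\in\Delta(f,g)$, make only the move of $g$, which is Case 1 with the roles interchanged. If $w'=w$, make both moves. Then $\Delta(f,g)$ is unchanged, the defects in $A$ still agree, and $|\Delta(f,h)|$ drops by two. We repeat with the same $a$ and $h$, which can happen at most $|V|$ times in a row.

After $O(|V|^2)$ moves, therefore, $\Delta(f,g)$ is empty. Neutral moves preserve parities on $A$. It remains to show that the moves we made preserve $Y$-sections.

Let such a move change the tuple at $C$ from $\alpha$ to $\alpha'=\alpha\oplus v\oplus w$, and put $\kappa=\alpha\oplus v$. No tuple of $C$ agrees with $\kappa$ on $A$. Otherwise exchange from $\alpha$ towards that tuple at $v$ would give a half-move or a move into $Y$, and both are successful.

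Now let $(\alpha_A,\eta)\in C$. Exchange from this tuple towards $\alpha'$ at $v$ cannot produce a tuple that agrees with $\kappa$ on $A$. It must therefore flip $v$ and $w$, giving $(\alpha'_A,\eta)\in C$. The converse follows by exchange at $w$, because $\alpha'\oplus w=\kappa$. ∎

*Proof of Lemma 15.* A full move leaves $\pi$ unchanged and does not increase $\operatorname{def}$. A half-move lowers $\operatorname{def}$ by one and lowers $\pi$ by at most one. So all moves preserve the inequality $\operatorname{def}(g)\le\pi(g)$.

By Observation 11, moving towards $f$ lets us assume $\operatorname{def}(g)\le1$. If $g$ is not a solution, then $\operatorname{def}(g)=1\le\pi(g)$. Apply Lemma 14 with $A=V$ and $r=1$. Case (b) is impossible because $\pi(g)\geq 1$, and the successful move in case (a) gives a solution. ∎

### 6.2 Proof of Theorem 16(1) and (2)

When step 3 is reached, every labeling from step 2 is known. Let $a,b$ be the defects of some $g\in\mathcal L$, and let $c$ be any variable. We claim that $c$ is paired with $a$ or with $b$.

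Take $f\in\mathcal L$ with defects $c$ and $d$. We may assume that neither is in $\{a,b\}$, as the claim is clear otherwise. The walk from $d$ towards $g$ is not augmenting, so it ends in a known labeling with defects $\{c,a\}$ or $\{c,b\}$. This proves the claim.

It follows that "not paired" is an equivalence relation. It has at least two classes since $\mathcal L$ is nonempty. This proves (1).

Every labeling added to $\mathcal L$ has a new signature, and there are at most $4|V|^2\sum_C|C|$ signatures. Each pass through the steps takes polynomial time and makes polynomially many calls.

The call in step 3 has weight less than $\mu/2$. If it finds a solution, then $g$ has no defect outside $P$, so the walk continues until it is augmenting or enters $P$. Its result has fewer than two defects, or it has two defects in $P$ and is not known. Thus step 5 is reached only if every class has $\mu(P)\le\mu/2$. This proves (2). ∎

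### 6.3 The final list

The answer "No" in step 3 is correct, because a solution of $I$ restricts to a solution of every projection. For the rest of Section 6, assume that step 6 is reached. Then every labeling recorded in the last pass is known.

Let $P_1,\dots,P_m$ be the classes. We abbreviate $f_{P_j}$ and $\gamma_{P_j}$ to $f_j$ and $\gamma_j$. The two defects of a known labeling lie in different classes. In step 4, a successful move would leave fewer than two defects, or two defects in the same class. So case (b) of Lemma 14 always occurred.

Consequently the $P_j$-section of $C$ at $f(C)$ is the same for all $f\in\mathcal L$ with a defect in $P_j$. Denote it by $C_j$, and let $I_j$ be the instance on $P_j$ with the relations $C_j$. A section depends only on the tuple $f(C)$, so by the definition of a known labeling,

$$I[P_j;f]=I_j\quad\text{for every known } f \text{ with a defect in }P_j. \tag{1}$$

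By step 5(a),

$$I_j\text{ has no solution.} \tag{2}$$

For $\gamma\in C$ put
$$B(\gamma)=\{j:\gamma_j\notin C_j\}.$$
By (1), a class that contains a defect of a known labeling $f$ is not in $B(f(C))$.

**Observation 17.** *Let $f$ and $f'$ be known labelings, where $f'$ arises from $f$ by a full move at $C$ from $P_k$ to $P_l$. If $l=k$, then $B(f'(C))=B(f(C))$. If $l\ne k$, then $l\in B(f(C))$ and $B(f'(C))=B(f(C))+k-l$.*

*Proof.* Only the classes $k$ and $l$ are affected, and we have $k\notin B(f(C))$ and $l\notin B(f'(C))$. This settles $l=k$.

Let $l\ne k$. By (1), $f'_l$ is a labeling of $I_l$. The assignment $f_l$ has no defect and differs from $f'_l$ only at $C$. By (2), we must have $f(C)_l\notin C_l$. Symmetrically, $f'(C)_k\notin C_k$. ∎

Let $x$ be a labeling of $I$. We say that class $j$ is

- *open* in $x$ if $x_j$ is a labeling of $I_j$ with exactly one defect;
- *closed at $C$* in $x$ if $x_j$ has no defect and flipping one port at $C$ turns it into a labeling of $I_j$.

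If every class is open or closed, we call $x$ *structured*. In that case, by (2), $B(x(C))$ is exactly the set of classes closed at $C$.

**Lemma 18.** *Every $f\in\mathcal L$ is structured.*

*Proof.* The classes of the two defects $u,v$ of $f$ are open by (1). Let $P_l$ be any other class. Take $g\in\mathcal L$ with defects $u$ and $c$, where $c\in P_l$. The walk in step 2 from $v$ towards $g$ is not augmenting, so it ends at $c$.

Let $f'$ be the first labeling on this walk with a defect in $P_l$. It is known, so $f'_l$ is a labeling of $I_l$. It differs from $f_l$ in a single port. Hence $l$ is closed in $f$. ∎

### 6.4 Stars

We must show that structured labelings stay structured under moves, even when they are not known. We do this one constraint at a time.

The *star* $I^C$ is obtained from $I$ by keeping $C$ and replacing every other constraint $D$ by the separate constraints $D_1,\dots,D_m$. It has the same variables and ports as $I$, but its classes interact only at $C$.

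For a structured labeling $x$ of $I$, define $x^C$ as follows: in every class that is closed at a constraint other than $C$, flip a port that makes it open. Then $x^C$ is a labeling of $I^C$ with $x^C(C)=x(C)$, and it keeps the defects of $x$. It has no defect in the classes of $B(x(C))$, and exactly one defect in every other class.

We need a standard fact going back to Bouchet [1], and include its short proof.

**Lemma 19.** *Let $M$ be a Δ-matroid and let $\kappa$ be any tuple on the same coordinates. Call a set $S$ independent if some tuple of $M$ agrees with $\kappa$ on $S$. These are the independent sets of a matroid $M(\kappa)$.*

*Proof.* Let $S$ and $T$ be independent, witnessed by $\alpha$ and $\beta$, with $|S|<|T|$. We show by induction on $|S\setminus T|$ that an element of $T\setminus S$ extends $S$. This is clear if $\beta$ agrees with $\kappa$ on $S$.

Otherwise choose $v\in S$ with $\beta(v)\ne\kappa(v)$; then $v\notin T$. Exchange from $\beta$ towards $\alpha$ at $v$ gives a tuple that agrees with $\kappa$ on $T+v$, except possibly at one element of $T\setminus S$. So there is an independent set $T'$ with $|T'|\ge|T|$, $T'\setminus S\subseteq T\setminus S$ and $|S\setminus T'|<|S\setminus T|$. Apply the induction hypothesis to $T'$. ∎

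**Lemma 20.** *For every constraint $C$ there is a number $\nu_C\le m-2$ with the following properties.*

1. *$|B(f(C))|=\nu_C$ for all $f\in\mathcal L$.*
2. *Let $j$ be a class, and let a labeling of $I^C$ have at most one defect in each class other than $j$. Then at most $\nu_C$ classes other than $j$ are free of defects.*

*Proof.* Fix $j$. Let $\mathcal D$ be the family of sets $S\subseteq\{1,\dots,m\}-j$ for which some labeling of $I^C$ has no defect in the classes of $S$ and exactly one defect in each class outside $S+j$. Nothing is required on $P_j$.

The family $\mathcal D$ is nonempty, and its characteristic vectors form a Δ-matroid by Proposition 3. To see this, replace each variable $v$ by two variables $v',v''$, one for each port, and add the constraint $v'+v''+d_v\equiv0\pmod 2$. For each $l\neq j$ add the constraint $z_l+\sum_{v\in P_l}d_v=1$, and project out $d_v$ for $v\in P_j$. The resulting relation on the $z_l$ is $\mathcal D$.

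By Lemma 19 with the all-ones tuple, the subsets of members of $\mathcal D$ are the independent sets of a matroid $\mathcal N$.

**Claim.** *If $f$ is known and has its defects in $P_j$ and $P_k$, then $B=B(f(C))$ is independent in $\mathcal N$ and $B+k$ is dependent.*

The statement depends only on the signature of $f$ at $C$, so we may assume $f\in\mathcal L$. The labeling $f^C$ shows that $B\in\mathcal D$.

Suppose $B+k$ is independent. Then some labeling $s$ of $I^C$ has no defect in the set $U=\bigcup_{l\in B+k}P_l$. In $I^C$, walk from the defect of $f^C$ in $P_k$ towards $s$. Since $s$ has no defect in $U$, some move of this walk is augmenting or leaves $U$. We show that this never happens.

Let $q$ be the port of $\partial f$ in $P_j$. Consider a labeling $x$ on the walk, reached without augmenting or leaving $U$. It agrees with $f^C$ outside $U$, and it has exactly one defect in $U$. Let this defect lie in $P_l$, and let $p$ be its port in $\partial x$. We maintain the following invariant:

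$$\text{some } g\in\mathcal L \text{ has } g(C)=x(C)\text{ and }\partial g=\{p,q\}.$$

At the start we take $g=f$. By (1), the invariant implies $x(C)_l\in C_l$, so $x_l$ is a labeling of $I_l$. Let the next move lead from $x$ to $x'$.

*The move is not at $C$.* It is then at some $D_l$, so it stays in $P_l$, and $x'_l$ is a labeling of $I_l$. By (2) the move is not augmenting. Let $p'$ be the port of $\partial x'$ in $P_l$. By (1), substituting $x'_l$ for $g_l$ gives a labeling of $I$. This labeling agrees with $g$ outside $P_l$ and at $C$. So step 5(b) recorded a labeling with signature $(C,x'(C),\{p',q\})$, and the invariant holds for $x'$.

*The move is at $C$.* The same move applies to $g$. Its result $g'$ is known by step 1, so it is a full move to some variable $w$. By Observation 17, the class of $w$ is $l$ or belongs to $B(x(C))$. We have $B(x(C))\subseteq B+k$, because $x(C)$ agrees with $f(C)$ outside $U$. Hence $w\in U$. The move is not augmenting for $x$, as $x$ has only one defect in $U$. The new defect has the same orientation in $x'$ and in $g'$. So the member of $\mathcal L$ that has the signature of $g'$ at $C$ verifies the invariant for $x'$.

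This contradiction proves the Claim.

Now consider a move between two known labelings with a defect in $P_j$, in which the other defect moves, starting in $P_k$. By Observation 17, the set $B$ at $C$ is either unchanged or replaced by $B+k-l$ with $l\in B$. By the Claim, both sets are independent and $k$ is spanned by $B$. So both sets have the same span in $\mathcal N$.

By step 4, any two members of $\mathcal L$ with a defect in $P_j$ can be brought by such moves to labelings that agree outside $P_j$. Therefore the sets $B(f(C))$ of all these members have one common span. For each $k\ne j$ some member has its defects in $P_j$ and $P_k$, so by the Claim this span contains $k$. Thus all these sets are bases of $\mathcal N$.

Any two classes contain the defects of a common member of $\mathcal L$. Hence the rank of $\mathcal N$ does not depend on $j$, and we call it $\nu_C$. It is at most $m-2$, since $B(f(C))$ avoids the two open classes of $f$. Parts 1 and 2 follow. ∎

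Call a labeling of $I^C$ *tight* if it has at most one defect in each class and exactly $\nu_C$ classes without defects. For $f\in\mathcal L$, the labeling $f^C$ is tight.

**Lemma 21.** *Let $x$ be a tight labeling of $I^C$.*

1. *Every move from $x$ is a full move that stays in its class or enters a class without defects. Its result is tight.*
2. *If $x$ has a defect in $P_j$, then $x(C)_j\in C_j$.*

*Proof.* Let the move start in $P_k$. If it is a half-move, choose another class $j$ that contains a defect; one exists because $m-\nu_C\ge2$. If it enters a class other than $k$ that contains a defect, let $j$ be that class. In both cases the result has $\nu_C+1$ classes other than $j$ without defects, contrary to Lemma 20(2). The remaining moves preserve tightness. This proves part 1.

For part 2, take $f\in\mathcal L$ with a defect in $P_j$. Apply Lemma 14 in $I^C$ to $x$ and $f^C$, with $Y=P_j$ and $r=m-\nu_C-1$. For $a\notin P_j$, the required labeling is $g^C$, where $g\in\mathcal L$ has one defect at $a$ and one in $P_j$.

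All labelings in the two sequences are tight and have a defect in $P_j$. By part 1, none admits a successful move, so case (b) holds. The $P_j$-section of $C$ at $x(C)$ therefore equals the one at $f(C)$, which is $C_j$. This section contains $x(C)_j$. ∎

### 6.5 Proof of Theorem 16(3)

Call a labeling $x$ of $I$ *regular* if it is structured and $|B(x(C))|=\nu_C$ for every $C$. The members of $\mathcal L$ are regular by Lemmas 18 and 20. We show that a move from a regular labeling is not augmenting and leads to a regular labeling.

Let the move lead from $x$ to $x'$, starting at a defect in $P_k$ and taking place at $C$. The same move applies to the tight labeling $x^C$. By Lemma 21(1), it is a full move to a class $l$, where $l=k$ or $l$ is closed at $C$ in $x$. In particular, it is not augmenting.

Its result in $I^C$ is tight and has a defect in $P_l$. Lemma 21(2) therefore gives $x'(C)_l\in C_l$. For $D\ne C$ we have $x'(D)_l=x(D)_l\in D_l$. So $l$ is open in $x'$.

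If $l\ne k$, then $k$ is closed at $C$ in $x'$, since flipping one port at $C$ restores $x_k$. All other classes are unchanged. The number of classes closed at each constraint is the same as before, so $x'$ is regular.

Thus no sequence of moves from a member of $\mathcal L$ contains an augmenting move. By Observation 11, no labeling of $I$ has fewer than two defects. ∎

## 7 Constraints of arity at most five

It remains to implement Solve in polynomial time when $\mu=0$. We replace small constraints by even Δ-matroids that may contain extra tuples. An extra tuple will cost one defect but also change the parity of one constraint, which is the trade that Lemma 15 permits.

**Lemma 22.** *Let $M$ be a Δ-matroid of arity at most five that has a tuple of parity $\varepsilon$. There is an even Δ-matroid $M^\varepsilon$ that contains all tuples of $M$ of parity $\varepsilon$, and whose tuples are all at Hamming distance at most one from $M$.*

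*Proof.* Let $d(\kappa)$ be the distance from $\kappa$ to $M$. The bases of the matroid $M(\kappa)$ of Lemma 19 are the sets on which the nearest tuples of $M$ agree with $\kappa$. Hence $v$ lies in a circuit of $M(\kappa)$ if and only if $d(\kappa\oplus v)=d(\kappa)-1$. In that case $v$ lies in no circuit of $M(\kappa\oplus v)$. We obtain:

> (∗) If $v$ lies in a circuit of $M(\kappa)$, then $d(\kappa\oplus v)=d(\kappa)-1$, and every circuit of $M(\kappa\oplus v)$ is a circuit of $M(\kappa)$ that avoids $v$.

Call a circuit *small* if it has at most two elements. Let $Q$ be the set of tuples $\kappa$ for which $M(\kappa)$ has no small circuit; note that $M\subseteq Q$. Define
$$M^\varepsilon=\{\gamma\in Q:\ \gamma\text{ has parity }\varepsilon\text{ and }d(\gamma)\le1\}.$$

We must check exchange. Let $\alpha,\beta\in M^\varepsilon$ and $u\in\alpha\,\Delta\,\beta$. If $\alpha$ and $\beta$ are at distance two, there is nothing to prove, so let their distance be four. Put $\kappa=\alpha\oplus u$ and $W=\kappa\,\Delta\,\beta$. Then $|W|=3$ and $d(\kappa)\le2$. We need $v\in W$ with $\kappa\oplus v\in Q$ and $d(\kappa\oplus v)\le1$.

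*Case 1: $\kappa\notin Q$.* Every small circuit of $M(\kappa)$ contains $u$, since $\alpha\in Q$, and meets $W$, since $\beta\in Q$. So it has the form $\{u,v\}$ with $v\in W$. There is only one, because elimination applied to two of them would give a small circuit avoiding $u$. By (∗), this $v$ works.

*Case 2: $\kappa\in Q\setminus M$.* The matroid $M(\kappa)$ has a circuit with at least three elements. As there are at most five coordinates, this circuit contains some $v\in W$. By (∗), this $v$ works.

*Case 3: $\kappa\in M$.* Now $d(\kappa\oplus v)\le1$ for every $v$. Suppose that $\kappa\oplus v\notin Q$ for all $v\in W$. A small circuit of $M(\kappa\oplus v)$ contains $v$, since $\kappa\in M$, and meets $W-v$, since $\beta\in Q$. Write it as $\{v,w(v)\}$. Then every tuple of $M$ that differs from $\kappa$ at $v$ also differs from $\kappa$ at $w(v)$.

Some tuple of $M$ does differ from $\kappa$ at $v$, because $\beta\in Q$. Exchange from $\kappa$ towards it at $v$ gives $\kappa\oplus v\oplus w(v)\in M$. This tuple differs from $\kappa$ at $w(v)$, and hence at $w(w(v))$, so $w(w(v))=v$. Thus $w$ is an involution without fixed points on the three-element set $W$, which is impossible. ∎

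*Solve for $\mu=0$.* By Lemma 13 it suffices to implement $\mathrm{Improve}_1$ on an instance $I$ of weight zero. Constraints with empty scope can be dropped, so all constraints are easy. Let $f$ be a member of the 1-family.

For every constraint $C$ and every $\beta\in C$ whose parity differs from that of $f(C)$, form an instance $I'$ as follows. Replace $C$ by $\{\beta\}$. Replace every other constraint $D$ of arity at most five by $D^\varepsilon$, where $\varepsilon$ is the parity of $f(D)$.

Each remaining relation is a singleton, or comes from a member of $\mathcal K$ by fixing and projecting. In the latter case, restore the original relation and attach $\{0\}$, $\{1\}$ or $\{0,1\}$ to each removed coordinate. All relations are now in $\mathcal K$, so Theorem 6 solves $I'$ in polynomial time.

Suppose that $I$ has a solution. A walk from the defect of $f$ towards it consists of full moves followed by one half-move. It ends in a solution that differs from $f$ in parity at exactly one constraint. This solution also solves one of the instances $I'$.

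Conversely, suppose that some $I'$ has a solution, and that it uses a tuple of $D^\varepsilon\setminus D$ at exactly $t$ constraints $D$. At each of them, flip one port to obtain a tuple of $D$. The result is a labeling $g$ of $I$ with at most $t$ defects. It differs from $f$ in parity at these $t$ constraints and at $C$. So $\operatorname{def}(g)\le\pi(g)$, and Lemma 15 gives a solution of $I$.

This implements $\mathrm{Improve}_1$ in polynomial time and completes the proofs of Theorems 7 and 8. ∎

Lemma 22 fails for arity six. Let $M=\{000,110,101,011,111\}$, and consider an even Δ-matroid that contains all even tuples of $M\times M$. Exchange from $(110,000)$ towards $(111,111)$ at the third coordinate gives, up to symmetry, $(111,100)$. Exchange from $(000,000)$ towards this tuple at the fourth coordinate gives, up to symmetry, $(100,100)$. That tuple is at distance two from $M\times M$. Removing the logarithm from Theorem 7 will therefore need more than covers of this kind.
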